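\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\EL{\mathrm{EL}}
\def\EU{\mathrm{EU}}
\def\FP{\mathrm{FP}}
\def\Hom{\mathrm{Hom}}
\def\rk{\mathrm{rk}}
\def\sr{\mathrm{sr}}
\def\usr{\mathrm{usr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Higher property (T) for automorphism groups]{Higher property (T) for automorphism groups of modules and quadratic modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for a finitely generated ring $R$ of finite stable rank the group $\EL_n(R)$ has the higher Kazhdan property $(T_k)$ once $n$ is large compared to $k$. In particular, this holds for the universal lattices $\SL_n(\Z[t_1,\ldots,t_d])$. The result extends to modules with a large free summand, to possibly singular quadratic modules of large Witt index and, over commutative rings, to super-reflexive coefficients. The proof is a homological stability argument based on Friedrich's connectivity theorems. As an application we construct linear groups with property $(T_k)$ that are not of type $\FP_2(\Q)$, which answers a question of Kazhdan.
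\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

A countable group $\Gamma$ has \emph{property $(T_k)$} if $H^j(\Gamma;V)=0$ for $1\leq j\leq k$ and every unitary representation $V$ with $V^\Gamma=0$. It has \emph{property $[T_k]$} if this holds without the condition $V^\Gamma=0$. For $k=1$ both notions agree with Kazhdan's property (T). They were introduced by Bader--Sauer~\cite{BS1}, who showed that lattices in simple Lie groups of rank $r$ have $(T_{r-1})$. The corresponding results for groups acting on buildings go back to Garland~\cite{Garland} and Dymara--Januszkiewicz~\cite{DJ}; see also~\cite{Marchionna}. The survey~\cite[Sec.~2]{BS2} points out that lattices are essentially the only known source of examples. We give a large class of examples by an argument that needs no ambient locally compact group.

\subsection{General Linear Groups}

Shalom and Vaserstein~\cite{Shalom} proved property (T) for the universal lattices $\SL_n(\Z[t_1,\ldots,t_d])$ with $n\geq3$. Ershov--Jaikin-Zapirain~\cite{EJ} extended this to the group $\EL_n(R)$ generated by the elementary matrices over any finitely generated ring $R$, and Fournier-Facio--Sauer--Schesler~\cite{FSS} have recently found a new proof for large $n$. To our knowledge, even $(T_2)$ was not known for $\SL_n(\Z[t])$ for any $n$.

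We treat all degrees and allow modules which are not free. Let $\rk(M)$ be the largest rank of a free summand of the $R$-module $M$, and let $\sr(R)$ be the stable rank of $R$. We write $\EL(M)$ for the subgroup of $\GL(M)$ generated by the transvections defined in Section~\ref{SecCpx}. In the range below we have $\EL(R^n)=\EL_n(R)$.

\begin{thma}
Let $R$ be a finitely generated ring of finite stable rank, and let $M$ be an $R$-module such that $M$ and $M^*=\Hom_R(M,R)$ are finitely generated. Then $\EL(M)$ has property $(T_k)$ if
\[\rk(M)\geq \sr(R)+2(k+4)^2.\]
In particular, $\SL_n(\Z[t_1,\ldots,t_d])$ has property $(T_k)$ for $n\geq d+2+2(k+4)^2$.
\end{thma}

The ring may be non-commutative, and the condition on $M^*$ is automatic if $R$ is Noetherian or $M$ is projective. One cannot replace $\EL(M)$ by the commutator subgroup of $\GL(M)$: for $R=\Z[t]$ and $M=R^n\oplus(R/tR)^2$ the group $\GL(M)$ surjects onto $\GL_2(\Z)$.

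Bader--Sauer conjecture that their theorem holds for isometric representations on all super-reflexive Banach spaces~\cite[Sec.~1]{BS2}. This is known in degree one, and for $L^p$-spaces by their work with S.~Bader and S.~Bader; see~\cite{BBBS, BS2}. Theorem~\ref{ThmMainGL}, which is the full version of Theorem~A, proves a stable form of the conjecture for $\SL_n(\Z)$ and over all other finitely generated commutative rings. Our bound then depends on the Banach space, so we do not obtain the conjecture itself. Our bounds are also quadratic in $k$, whereas the bound of~\cite{BS1} for $R=\Z$ is linear.

\subsection{Unitary Groups}

Let $(R,\eps,\Lambda)$ be a ring with anti-involution and form parameter. For a quadratic module $M$ we write $g(M)$ for its Witt index and $\EU(M)$ for its elementary unitary group. These notions, and the module $\Lambda/\Lambda_{\min}$, are recalled in Section~\ref{SecCpxU}. The role of the stable rank is now played by the unitary stable rank $\usr(R)$. Property (T) for hyperbolic unitary groups has been studied by Ershov--Jaikin-Zapirain--Kassabov~\cite{EJK}.

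\begin{thmb}
Let $R$ be a finitely generated ring of finite unitary stable rank such that $\Lambda/\Lambda_{\min}$ is a finitely generated $R$-module. For a finitely generated quadratic module $M$ the group $\EU(M)$ has property $(T_k)$ if
\[g(M)\geq\usr(R)+3(k+4)^2.\]
\end{thmb}

No non-degeneracy is required of the form. The theorem covers the elementary symplectic and even split orthogonal groups over all finitely generated commutative rings. Its full version is Theorem~\ref{ThmMainU}.

Both proofs start from the work of Friedrich~\cite{F}. She showed that the connectivity theorems of van der Kallen~\cite{vdK} and Mirzaii--van der Kallen~\cite{MvdK} only need a large free or hyperbolic summand, because the rest of the module can be absorbed into one further coordinate when the stable range condition is applied. We use her complexes to show that restriction to the group of a slightly smaller module is \emph{injective} on cohomology with unitary coefficients. Here a Garland-type estimate replaces the polynomiality of the coefficients that is assumed in~\cite{F,RWW}. We then use commuting affine subgroups to show that a sufficiently long composite of these restrictions is \emph{zero}.

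\subsection{Finiteness Properties}

Groups with property (T) are finitely generated, or equivalently of type $\FP_1(\Q)$. Kazhdan has asked whether $(T_k)$ implies $\FP_k(\Q)$, see~\cite[Sec.~2.1]{BS2}. The examples discussed there are not finitely presented, but they are of type $\FP_\infty(\Q)$. Theorem~A applies to rings which are not finitely presented, and this gives a negative answer for all $k\geq2$.

\begin{thmc}
For every $k\geq2$ there is a finitely generated linear group which has properties $(T_k)$ and $[T_2]$ and is not of type $\FP_2(\Q)$.
\end{thmc}

\section{Higher Property (T) for General Linear Groups}\label{ChGL}

In this chapter we prove Theorem~A. The first two sections contain the algebraic and analytic preparations. We prove injectivity of the restriction maps in Section~\ref{SecInj} and their vanishing in Section~\ref{SecZero}, and combine the two by an induction on the degree.

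Throughout the paper $R$ is a non-zero unital ring which is finitely generated as a ring, and modules are right modules. The condition $(\mathrm S_n)$ says that whenever $Ra_1+\cdots+Ra_{n+1}=R$ there are $t_i\in R$ with $\sum_{i\leq n}R(a_i+t_ia_{n+1})=R$. The stable rank is the least $n\geq1$ for which this holds, and $(\mathrm S_n)$ then holds for all $n\geq\sr(R)$~\cite{VasDim}. A commutative Noetherian ring of Krull dimension $d$ has stable rank at most $d+1$. In this chapter $s=\sr(R)$ is finite.

\subsection{The Complex and its Stabilisers}\label{SecCpx}

For a module $X$ let $W(X)$ be the semisimplicial set whose $p$-simplices are the sequences $\sigma=((x_0,\phi_0),\ldots,(x_p,\phi_p))$ in $X\times X^*$ with $\phi_i(x_j)=\delta_{i,j}$. The face maps $d_i$ delete an entry. The \emph{complement} of $\sigma$ is $X_\sigma=\bigcap\ker\phi_i$, and the stabiliser of $\sigma$ in $\GL(X)$ is $\GL(X_\sigma)$.

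A vertex $v=(e,\phi)$ determines two groups of \emph{transvections}
\[T^+(v)=\{x\mapsto x+u\phi(x)\mid u\in X_v\},\qquad T^-(v)=\{x\mapsto x+e\psi(x)\mid\psi\in X^*,\ \psi(e)=0\}.\]
They are isomorphic to $X_v$ and $X_v^*$ and are normalised by the stabiliser of $v$. We define $\EL(X)$ to be the subgroup generated by all $T^\pm(v)$. It is normal in $\GL(X)$. If $(v,\sigma)$ is a simplex then $v$ is also a vertex of $W(X_\sigma)$, and we denote its transvection groups in $\GL(X_\sigma)$ by $T^\pm(v;\sigma)$. These are subgroups of $T^\pm(v)=T^\pm(v;\emptyset)$, so $\EL(X_\sigma)\leq\EL(X)$.

We fix a module $M_0$ such that $M_0$ and $M_0^*$ are finitely generated, and put
\[X_m=M_0\oplus R^m,\qquad G_m=\GL(X_m),\qquad\Gamma_m=\EL(X_m),\qquad W_m=W(X_m).\]
The basis $e_1,\ldots,e_m$ of $R^m$ gives \emph{standard} vertices $v_1,\ldots,v_m$. We write $\Gamma_\sigma$ for the stabiliser in $\Gamma_m$ of a simplex $\sigma$. The group $\SL_m(\Z)$ acts on $X_m$ through $\Gamma_m$, as it is generated by elementary matrices.

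\begin{thm}[{Friedrich~\cite[Lemma~2.8]{F}}]\label{ThmConn}
The semisimplicial set $W_m$ is $\lfloor\frac{m-s-2}{2}\rfloor$-connected.
\end{thm}

We only use that $W_m$ is $k$-connected for $m\geq s+2k+3$. The next lemma isolates the way in which the summand $M_0$ is handled in~\cite{F}.

\begin{lem}\label{LemFold}
Let $l\geq\sr(R)$ and let $J$ be a left ideal with $Ra_1+\cdots+Ra_l+Ra+J=R$. Then there are $t_i\in R$ with $\sum R(a_i+t_ia)+J=R$.
\end{lem}

\begin{proof}
Write $1=\sum r_ia_i+ra+j$ with $j\in J$, and apply $(\mathrm S_l)$ to $(a_1,\ldots,a_l,ra+j)$.
\end{proof}

For free modules the following two lemmas are classical results of Bass and Vaserstein, see~\cite{VasGL}.

\begin{lem}[Transitivity]\label{LemTrans}
For $m\geq s+2$ every vertex of $W_m$ is mapped to $v_m$ by a product of two elements of $T^+(v_m)$ and two elements of $T^-(v_m)$. Hence, these two groups generate $\Gamma_m$, and $\Gamma_m$ acts transitively on the $p$-simplices for $m-p\geq s+2$.
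\end{lem}

\begin{proof}
Let $v_m=(e,\phi)$ and let $(x,\phi')$ be a vertex. Write $x=x_0+\sum_{i<m}e_ia_i+ea$ with $x_0\in M_0$. Lemma~\ref{LemFold}, with $J=\{\psi(x_0)\mid\psi\in M_0^*\}$, gives an element of $T^+(v_m)$ after whose application some functional on $X_{m-1}$ takes the value $1$ on the component of $x$ in $X_{m-1}$. An element of $T^-(v_m)$ then makes $a=1$, and an element of $T^+(v_m)$ makes $x=e$. Finally, $1+e(\phi'-\phi)\in T^-(v_m)$ maps $(e,\phi')$ to $(e,\phi)$.

The group generated by $T^\pm(v_m)$ is thus transitive on vertices, so it contains all $T^\pm(v)$. The last claim follows by induction on $p$, using $\Gamma_{m-1}\leq\Gamma_m$.
\end{proof}

\begin{lem}[Stabilisers]\label{LemStab}
For $m\geq s+5$ we have $\Gamma_m\cap G_{m-1}=\Gamma_{m-1}$. Hence, a $p$-simplex $\sigma$ of $W_m$ has $\Gamma_\sigma=\EL(X_\sigma)\cong\Gamma_{m-p-1}$ if $m-p\geq s+5$.
\end{lem}

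\begin{proof}
We first find a presentation of $G_m$, as in~\cite{Brown}. Let $t\in G_m$ exchange the summands numbered $m$ and $m-1$, and let $a\in G_{m-1}$ exchange those numbered $m-1$ and $m-2$. Put
\[\tilde G=\langle G_{m-1},t\mid [t,G_{m-2}]=1,\ tat=ata\rangle.\]
The map $\tilde G\to G_m$ is onto because $W_m$ is connected and has one orbit of edges. Consider the $2$-dimensional semisimplicial set with $p$-simplices $\tilde G/G_{m-p-1}$, where the edge $[g]$ runs from $[g]$ to $[gt]$ and the triangle $[g]$ has edges $[g]$, $[ga]$, and $[gta]$. The relations show that it is well-defined, and it is connected. The kernel of $\tilde G\to G_m$ acts freely on it, and the quotient is the $2$-skeleton of $W_m$ by Lemma~\ref{LemTrans}. As $W_m$ is simply-connected, we get $\tilde G=G_m$.

By Lemma~\ref{LemTrans} we have $G_{m-1}=\Gamma_{m-1}G_{m-3}$, so the class of $a$ is central in $G_{m-1}/\Gamma_{m-1}$. Sending $t$ to this class extends the quotient map to a homomorphism $G_m\to G_{m-1}/\Gamma_{m-1}$. Its kernel contains all conjugates of $\Gamma_{m-1}$. Since $T^\pm(v_m)=T^\pm(v_m;v_1)T^\pm(v_m;v_2)$, it contains $\Gamma_m$, and the claim follows.
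\end{proof}

\begin{lem}\label{LemSub}
Let $v=v_m$ with $m\geq 3$, and let $T$ stand for $T^+$ or $T^-$.
\begin{enumerate}
\item Each $T(v;\sigma)$ is normal in $T(v)$. If $\sigma$ and $\sigma'$ consist of standard vertices then $T(v;\sigma)T(v;\sigma')=T(v;\sigma\cap\sigma')$.
\item There are $2^{\lfloor(m-2)/2\rfloor}$ vertices $v'$ of $W(X_v)$ such that any two of the groups $T(v;v')$ generate $T(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
The subgroup $T(v;\sigma)$ corresponds to the summand $X_{(v,\sigma)}$ of $X_v$ or to its dual, which gives~(1). For~(2) let $h=\lfloor(m-2)/2\rfloor$. For $z\in\{0,1\}^h$ take the vector $(1,z,0)$ and the covector $(1,0,z)$ in $\Z\oplus\Z^h\oplus\Z^h\subseteq\Z^{m-1}$. They pair to $1$ and so define a vertex. Two distinct non-zero vectors with entries in $\{0,1\}$ have a $2\times2$-minor equal to $\pm1$. Therefore, the kernels of two of the covectors span $\Z^{m-1}$, and the annihilators of two of the vectors span its dual.
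\end{proof}

For $r\geq3$ the decomposition $X_{m+r}=X_m\oplus R^r$ gives subgroups
\[F=\EL_r(R),\qquad N^+=\Hom_R(R^r,X_m),\qquad N^-=\Hom_R(X_m,R^r),\qquad A^\pm=F\ltimes N^\pm\]
of $\Gamma_{m+r}$, where $N^\pm$ consist of block unitriangular matrices. The group $G_m$ centralises $F$ and normalises $N^\pm$, and we have $T^\pm(v_{m+r})\leq A^\pm$.

\begin{lem}\label{LemAffine}
The groups $A^\pm$ are perfect. There is a finite subset of $N^\pm$ such that every element of $N^\pm$ is a product of a bounded number of $F$-conjugates of its elements.
\end{lem}

\begin{proof}
The group $F$ is perfect. In $N^+=X_m^r$ we have $(0,xa,0,\ldots)=(x,xa,0,\ldots)-(x,0,0,\ldots)$, and the two rows on the right are $F$-conjugate. The same holds in any two positions. Letting $x$ run through a finite generating set of $X_m$ gives both claims. For $N^-$ we use $X_m^*$ instead.
\end{proof}

Together with Lemma~\ref{LemTrans} this shows that $\Gamma_m$ is perfect for $m\geq s+2$.

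\subsection{Invariant Vectors and Spectral Gaps}

By a \emph{representation} we mean an action by linear isometries on a real uniformly convex Banach space $V$. Unless $R$ is commutative, we require $V$ to be a Hilbert space.

Let $K$ be a group acting in this way. By the mean ergodic theorem the closed convex hull of an orbit $Kw$ contains exactly one $K$-fixed vector $P_Kw$, and $P_K$ is a linear projection onto $V^K$ of norm at most $1$. It commutes with all bounded operators that commute with $K$, and $gP_Kg^{-1}=P_{gKg^{-1}}$ for every linear isometry $g$ of $V$. For $K\leq K'$ we have $P_KP_{K'}=P_{K'}P_K=P_{K'}$. If $K$ and $K'$ normalise each other then $P_KP_{K'}=P_{K'}P_K=P_{KK'}$. Since $P_Kw=P_K(\frac12(w+P_Kw))$, there is a positive function $\eta$, depending only on the modulus of convexity, such that
\begin{equation}\label{EqConvex}
\|w\|\leq1\text{ and }\|w-P_Kw\|\geq\delta\quad\Longrightarrow\quad\|P_Kw\|\leq\|w\|-\eta(\delta).
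\end{equation}

We say that $K$ has a \emph{gap} on $V$ if there are a finite set $S\subseteq K$ and a constant $C$ with
\[\|w-P_Kw\|\leq C\max_{g\in S}\|gw-w\|\quad\text{for all }w\in V.\]
By uniform convexity the average $\nu$ of the operators $\frac12(1+g)$, $g\in S$, then has norm less than $1$ on $\ker P_K$. Thus, the element $1-\nu$ of the augmentation ideal of $\R[K]$ acts bijectively on every closed $K$-invariant subspace of $\ker P_K$.

The following is our only input about property (T). It is due to Ershov--Jaikin-Zapirain~\cite{EJ} for Hilbert spaces. For commutative rings and uniformly convex spaces it follows from Oppenheim's fixed point theorem~\cite{Op2}; the case $R=\Z$ is in~\cite{Op1}.

\begin{thm}\label{ThmInput}
For $r\geq3$ the group $\EL_r(R)$ has a gap on each of its representations.
\end{thm}

\begin{lem}\label{LemAffineGap}
The groups $A^\pm$ have a gap on each of their representations.
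\end{lem}

\begin{proof}
Take the union of a finite set giving the gap of $F$ and the finite set of Lemma~\ref{LemAffine}, and suppose that its elements move $w$ by at most $\delta$. Then $w'=P_Fw$ has distance $O(\delta)$ from $w$. As $w'$ is fixed by $F$, Lemma~\ref{LemAffine} shows that its whole $A^\pm$-orbit lies within $O(\delta)$ of $w'$. So does $P_{A^\pm}w'=P_{A^\pm}w$.
\end{proof}

The next proof is a version of arguments of Shalom~\cite{Shalom} and Mimura~\cite{Mimura}.

\begin{lem}\label{LemGap}
Let $m\geq s+5$, let $V$ be a representation of $\Gamma_m$ with $V^{\Gamma_m}=0$, and write $P^\pm=P_{T^\pm(v_m)}$. Then the operator $\partial=(1-P^+,1-P^-)\colon V\to V\oplus V$ is bounded below.
\end{lem}

\begin{proof}
We give $V\oplus V$ the $\ell^2$-norm. The operator $\partial$ is injective by Lemma~\ref{LemTrans}. By Lemma~\ref{LemAffineGap} there are a finite set $S\subseteq\Gamma_m$ and a constant $C$ with
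\begin{equation}\label{EqRel}
\|\partial w\|\leq C\max_{g\in S}\|gw-w\|.
\end{equation}
Suppose that for each $j\geq2$ there is a unit vector $u_j$ with $\|\partial u_j\|\leq j^{-2}$. Let $w_j$ minimise the convex function $\|\partial w\|+\|w-u_j\|/j$. Then $\|w_j-u_j\|\leq1/j$, so $w_j\neq0$, and
\[\|\partial(w_j+z)\|\geq\|\partial w_j\|-\|z\|/j\quad\text{for all }z\in V.\]
This inequality is preserved when we rescale $w_j$ so that $\|\partial w_j\|=1$. Let $V_\omega$ be an ultrapower of $V$, which is again uniformly convex. The unit vector $\xi=(\partial w_j)_j$ satisfies $\|\xi+\partial z\|\geq1$ for all $z\in V_\omega$.

Elements of $T^\pm(v_m)$ move $w_j$ by at most $2$, so $b(g)=(gw_j-w_j)_j$ defines a cocycle $\Gamma_m\to V_\omega$. An element $g\in\Gamma_{m-1}$ commutes with $P^\pm$, so $\|\xi+\partial b(g)\|=1$. Strict convexity gives $\partial b(g)=0$, and hence $b(g)$ is fixed by $\Gamma_m$. Thus, $b$ restricts to a homomorphism on the perfect group $\Gamma_{m-1}$ and vanishes there. By Lemmas~\ref{LemTrans} and~\ref{LemStab} it is bounded by $8$ on $\Gamma_m$. The affine action defined by $b$ therefore has a fixed point $z=(z_j)_j$, namely the circumcentre of an orbit. Applying~\eqref{EqRel} to $w_j+z_j$ gives $\xi+\partial z=0$, a contradiction.
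\end{proof}

\subsection{Injectivity of the Restriction Map}\label{SecInj}

We first show that the fixed spaces of two adjacent vertices are almost independent.

\begin{lem}\label{LemAngle}
There are numbers $\theta_m\to0$, depending only on the modulus of convexity of $V$, with the following property. If $m\geq s+5$, $V$ is a representation of $\Gamma_m$, and $(v,v')$ is an edge of $W_m$, then
\[\|P_{\Gamma_{v'}}w-P_{\Gamma_m}w\|\leq\theta_m\|w\|\quad\text{for all }w\in V^{\Gamma_v}.\]
For Hilbert spaces we can take $\theta_m=64\cdot2^{-\lfloor(m-2)/2\rfloor/2}$.
\end{lem}

\begin{proof}
We may assume $(v,v')=(v_m,v_{m-1})$. Replacing $w$ by $w-P_{\Gamma_m}w$ at most doubles its norm, and does not increase it in a Hilbert space. So we may also assume $V^{\Gamma_m}=0$. Put $P^\pm=P_{T^\pm(v)}$ and $P_0^\pm=P_{T^\pm(v;v')}$. We claim that there are $\delta_m\to0$ with
\begin{equation}\label{EqClose}
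\|P_0^\pm w-P^\pm w\|\leq\delta_m\quad\text{for all unit vectors }w\in V^{\Gamma_v}.
\end{equation}
We drop the sign while proving this. In a Hilbert space the projections $P_{T(v;v'')}-P$, for the vertices $v''$ of Lemma~\ref{LemSub}~(2), are mutually orthogonal. They are all $\Gamma_v$-conjugate to $P_0-P$, so we can take $\delta_m^2=2^{-\lfloor(m-2)/2\rfloor}$.

In general, let $\sigma_i=(v_{i+1},\ldots,v_{m-1})$ and $w_i=P_{T(v;\sigma_i)}w$ for $0\leq i\leq m-1$. The groups $T(v;\sigma_i)$ increase with $i$, so $\|w_i\|-\|w_{i+1}\|\leq1/(m-1)$ for some $i$. By~\eqref{EqConvex} we get $\|w_i-w_{i+1}\|\leq\delta_m$ for suitable $\delta_m\to0$. A signed permutation in $\Gamma_v$ exchanging the summands $i+1$ and $m-1$ turns this into
\[\|P_{T(v;\sigma_i)}w-P_{T(v;\sigma_i\setminus v')}w\|\leq\delta_m.\]
Applying $P_0$ and using Lemma~\ref{LemSub}~(1) yields~\eqref{EqClose}.

The operator $B=\frac12(P^++P^-)$ preserves $V^{\Gamma_v}$. Let $\rho$ be its norm on this subspace. For a unit vector $w\in V^{\Gamma_v}$ put $a^\pm=\|w-P^\pm w\|$. By Lemma~\ref{LemTrans} each element of $\Gamma_m$ moves $w$ by at most $4(a^++a^-)$. As $P_{\Gamma_m}w=0$, we have $a^++a^-\geq\frac14$. Hence, $\rho\leq1-\frac12\eta(\frac18)$. In a Hilbert space $B$ is positive and $\langle Bw,w\rangle=1-\frac12((a^+)^2+(a^-)^2)$, so $\rho\leq1-\frac1{64}$.

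Finally, let $\theta$ be the norm of $P_{\Gamma_{v'}}$ on $V^{\Gamma_v}$. We have $P_{\Gamma_{v'}}=P_{\Gamma_{v'}}P_0^\pm$, so~\eqref{EqClose} gives $\theta\leq\theta\rho+\delta_m$. Thus, $\theta\leq\delta_m/(1-\rho)$.
\end{proof}

For an $\R[\Gamma_n]$-module $V$ let $C^p$ be the module of all functions from the $p$-simplices of $W_n$ to $V$. Let $D^\bullet\subseteq C^\bullet$ be the subcomplex of $\Gamma_n$-equivariant functions. If $\Gamma_n$ is transitive on $p$-simplices then evaluation at $\sigma$ identifies $D^p$ with $V^{\Gamma_\sigma}$. The following is a form of Garland's method~\cite{Garland}.

\begin{lem}\label{LemGarland}
Let $V$ be a representation of $\Gamma_n$. If $p\geq1$, $n-p\geq s+5$, and $(p+1)\theta_{n-p}<1$, then $H^p(D^\bullet)=0$.
\end{lem}

\begin{proof}
For $f$ in $D^p$ or $D^{p+1}$ define $(hf)(\tau)=P_{\Gamma_\tau}f(v,\tau)$, where $v$ is any vertex for which $(v,\tau)$ is a simplex. Since $\Gamma_\tau$ is transitive on these vertices, $hf$ is well-defined and equivariant. For $f\in D^p$ and a $(p+1)$-simplex $(v,\sigma)$ we compute
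\[(f-hdf-dhf)(\sigma)=\sum_{i=0}^p(-1)^i\bigl(P_{\Gamma_\sigma}-P_{\Gamma_{d_i\sigma}}\bigr)f(v,d_i\sigma).\]
The vertex $v$ and the $i$-th vertex of $\sigma$ form an edge of $W(X_{d_i\sigma})\cong W_{n-p}$. By Lemma~\ref{LemAngle} for the group $\Gamma_{d_i\sigma}\cong\Gamma_{n-p}$, each summand has norm at most $\theta_{n-p}\|f\|$. So $\|1-dh\|<1$ on the Banach space of $p$-cocycles, and $dh$ maps this space onto itself.
\end{proof}

\begin{prop}\label{PropInj}
Let $n\geq s+4k+7$ and let $V$ be an $\R[\Gamma_n]$-module. Assume that
\begin{enumerate}
\item $H^p(D^\bullet)=0$ for $1\leq p\leq k+1$,
\item $H^q(\Gamma_\sigma;V^{\Gamma_\sigma})\to H^q(\Gamma_\sigma;V)$ is bijective for $q<k$ and all $p$-simplices $\sigma$ with $p\leq k-q+2$.
\end{enumerate}
Then $H^k(\Gamma_n;V)\to H^k(\Gamma_{n-1};V)$ is injective. If $\Gamma_n$ acts trivially on $V$ then both assumptions hold and this map is bijective.
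\end{prop}

\begin{proof}
For a trivial module (2) is obvious, and in degrees at most $k+2$ the complex $D^\bullet$ is $V\xrightarrow{0}V\xrightarrow{1}V\xrightarrow{0}\cdots$, which gives~(1). We now use induction on $k$, the case $k=0$ being clear. As $W_n$ is $k$-connected, the spectral sequence
\[E_1^{p,q}=H^q(\Gamma_n;C^p)\]
converges to $H^k(\Gamma_n;V)$ in total degree $k$. For $p\leq k+2$, Shapiro's lemma gives $E_1^{p,q}=H^q(\Gamma_\sigma;V)$ for a $p$-simplex $\sigma$, and $\Gamma_\sigma$ is conjugate to $\Gamma_{n-p-1}$.

The inclusion of the complex of trivial modules $D^\bullet$ induces a map of complexes $H^q(\Gamma_n;D^\bullet)\to E_1^{\bullet,q}$. In degree $p$ it is the composite
\[H^q(\Gamma_n;V^{\Gamma_\sigma})\longrightarrow H^q(\Gamma_\sigma;V^{\Gamma_\sigma})\longrightarrow H^q(\Gamma_\sigma;V),\]
where the first two groups have trivial coefficients. Let $q<k$ and $p\leq k-q+2$. Then $n-p\geq s+4q+7$, so the first map is bijective by induction, and the second is bijective by~(2). The functor $H^q(\Gamma_n;-)=\Hom_\R(H_q(\Gamma_n;\R),-)$ is exact on trivial modules. Hence, (1) gives $E_2^{p,q}=0$ for $q<k$ and $1\leq p\leq k-q+1$.

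It follows that restriction identifies $H^k(\Gamma_n;V)$ with the kernel of $d_1\colon E_1^{0,k}\to E_1^{1,k}$. A signed permutation of the last two summands lies in $\Gamma_n$, maps $v_n$ to $v_{n-1}$, and centralises $\Gamma_{n-2}$. So for trivial coefficients the two face maps agree and $d_1=0$.
\end{proof}

\subsection{Vanishing of the Restriction Map}\label{SecZero}

In degree one, commuting copies of a small group play a central role in the proofs of property (T) in~\cite{KKN,Nitsche}. We use them through the following lemma.

\begin{lem}\label{LemProduct}
Let $A_1\times\cdots\times A_l$ be a normal subgroup of a group $K$ and let $Y$ be an $\R[K]$-module. Suppose that for each $i$ some element of the augmentation ideal of $\R[A_i]$ acts bijectively on $Y$. Then $H^q(K;Y)=0$ for $q<l$.
\end{lem}

\begin{proof}
By the Hochschild--Serre spectral sequence we may assume $K=A_1\times A'$, where $A'=A_2\times\cdots\times A_l$. By induction $H^q(A';Y)=0$ for $q<l-1$. The given element of $\R[A_1]$ is an automorphism of the $A'$-module $Y$, so it acts bijectively on $H^{l-1}(A';Y)$. It also kills the $A_1$-invariants of this group, which therefore vanish. The claim follows from the spectral sequence for $A'\trianglelefteq K$.
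\end{proof}

An operator on $V$ that commutes with $\Gamma_m$ acts on $H^k(\Gamma_m;V)$. Let $y\in H^k(\Gamma_m;V)$ be restricted from $\Gamma_n$ and let $K\leq\Gamma_n$ centralise $\Gamma_m$. Then $K$ fixes $y$, since inner automorphisms act trivially on cohomology. If $K$ has a gap on $V$ then $1-\nu$ kills $y$ and is an automorphism of the $\Gamma_m$-module $\ker P_K$. Thus,
\begin{equation}\label{EqCentral}
P_Ky=y.
\end{equation}
The main point is that the same formula holds for the groups $N^\pm$, although they do not centralise $\Gamma_m$.

\begin{prop}\label{PropZero}
Let $m\geq s+5$ and $r=3(k+1)$. For a representation $V$ of $\Gamma_{m+r}$ without non-zero invariant vectors, the restriction $H^k(\Gamma_{m+r};V)\to H^k(\Gamma_m;V)$ is zero.
\end{prop}

\begin{proof}
Let $y$ be in the image and let $N$ be $N^+$ or $N^-$. We write $N=Y\otimes_\Z\Z^r$, where $Y$ is $X_m$ or $X_m^*$. For $b\in\Z^r$ put $P_b=P_{Y\otimes b}$ and $Q_b=1-P_b$. These projections commute with each other and with $\Gamma_m$.

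Divide the $r$ coordinates into $l=k+1$ blocks of size three. The $i$-th block gives a subgroup $A_i=\EL_3(R)\ltimes Y^3$ of $F\ltimes N$. These subgroups commute and are normalised by $\Gamma_m$. The projection $\Pi=\prod_i(1-P_{A_i})$ therefore commutes with $K=\Gamma_m\ltimes(A_1\times\cdots\times A_l)$. By Lemmas~\ref{LemAffineGap} and~\ref{LemProduct} we have $H^k(K;\Pi V)=0$. Since $y$ is restricted from $K$, we get
\begin{equation}\label{EqPi}
\Pi y=0.
\end{equation}

Let $b_i$ be a standard basis vector in the $i$-th block. As $Y\otimes b_i\leq A_i$, we have $Q_{b_i}=Q_{b_i}(1-P_{A_i})$, and so $Q_{b_1}\cdots Q_{b_l}y=0$. Every element of $\SL_r(\Z)$ acts on $N$ as conjugation by an element of $F$, and $F$ fixes $y$. Hence,
\begin{equation}\label{EqQ}
Q_{b_1}Q_{c_2}\cdots Q_{c_l}\,y=0\quad\text{for all choices }c_i\in\{b_i,b_i+b_1\}.
\end{equation}
The group generated by $Y\otimes b_i$ and $Y\otimes(b_i+b_1)$ contains $Y\otimes b_1$, so $Q_{b_1}P_{b_i}P_{b_i+b_1}=0$. This gives
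\[Q_{b_1}=Q_{b_1}\prod_{i=2}^l\bigl(1-P_{b_i}P_{b_i+b_1}\bigr)=Q_{b_1}\prod_{i=2}^l\bigl(Q_{b_i}+P_{b_i}Q_{b_i+b_1}\bigr).\]
After expanding the last product, every term kills $y$ by~\eqref{EqQ}. Thus, $P_{b_1}y=y$. Conjugating by $F$, we obtain the same for all basis vectors of $\Z^r$, and so $P_Ny=y$.

By~\eqref{EqCentral} and Theorem~\ref{ThmInput} we also have $P_Fy=y$. Therefore, $y$ is fixed by $B=\frac12(P_{A^+}+P_{A^-})$. Since $T^\pm(v_{m+r})\leq A^\pm$, Lemma~\ref{LemGap} and~\eqref{EqConvex} give $\|B\|<1$. So $1-B$ is an automorphism of the $\Gamma_m$-module $V$, and $y=0$.
\end{proof}

\subsection{Higher Property (T)}

We can now prove the full version of Theorem~A.

\begin{thm}\label{ThmMainGL}
Let $R$ and $M$ be as in Theorem~A and let $\EL(M)\leq\Gamma\leq\GL(M)$. Let $\Gamma$ act by linear isometries on a Banach space $V$ with $V^{\EL(M)}=0$. Then $H^j(\Gamma;V)=0$ for all $j\leq k$ if
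\begin{enumerate}
\item $V$ is a Hilbert space and $\rk(M)\geq\sr(R)+2(k+4)^2$, or
\item $R$ is commutative, $V$ is super-reflexive, and $\rk(M)\geq\sr(R)+2(k+4)^2+c$, where $c$ depends only on $k$ and the Banach space $V$.
\end{enumerate}
\end{thm}

\begin{proof}
By the Hochschild--Serre spectral sequence it suffices to treat $\Gamma=\EL(M)$. In case~(1) put $c=0$. In case~(2) we choose an equivalent uniformly convex norm on $V$ which is invariant under all linear isometries~\cite[Prop.~2.3]{BFGM}, and $c\geq0$ such that $(k+2)\theta_m<1$ for all $m\geq c$.

Put $n_j=s+c+2(j+4)^2$. We show by induction on $j\leq k$ that $H^j(\Gamma_n;V')=0$ for all $n\geq n_j$ and all representations of $\Gamma_n$ on closed subspaces $V'\subseteq V$ with $(V')^{\Gamma_n}=0$. This suffices, as $M\cong M_0\oplus R^{n_k}$ for some $M_0$. The case $j=0$ is trivial.

Let $j\geq1$, $n\geq n_j$, and $m=n-3(j+1)$. Then
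\[m\geq n_{j-1}+4\geq\max\{s+c+4j+7,\ 3j+33\}.\]
We check the assumptions of Proposition~\ref{PropInj} in degree $j$ for every $\Gamma_{n'}$ with $m<n'\leq n$. For $1\leq p\leq j+1$ we have $(p+1)\theta_{n'-p}<1$. In case~(2) this holds by the choice of $c$. In case~(1) we have $n'-p\geq2j+32$, so $\theta_{n'-p}\leq2^{-(j+3)/2}<1/(j+2)$. Lemma~\ref{LemGarland} now gives the first assumption. For $q<j$ and $p\leq j-q+2$ we have $n'-p-1\geq n'-4(j-q)\geq n_q$. So $H^q(\Gamma_\sigma;\ker P_{\Gamma_\sigma})=0$ for every $p$-simplex $\sigma$ by induction, which gives the second assumption.

Hence, $H^j(\Gamma_n;V')\to H^j(\Gamma_m;V')$ is injective. It is zero by Proposition~\ref{PropZero}.
\end{proof}

For $R=\Z[t_1,\ldots,t_d]$ we have $\sr(R)\leq d+2$, and $\EL_n(R)=\SL_n(R)$ for $n\geq3$ by Suslin~\cite{Suslin}. This completes the proof of Theorem~A. The first part of the following corollary is closely related to Charney's work on congruence subgroups~\cite{Charney}.

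\begin{cor}
\leavevmode
\begin{enumerate}
\item In the situation of Theorem~A, every subgroup $\Gamma$ of finite index in $\EL(M)$ has $(T_k)$, and $H^j(\EL(M);\R)\to H^j(\Gamma;\R)$ is bijective for $j\leq k$.
\item The group $\SL_n(\F_q[t_1,\ldots,t_d])$ has $[T_k]$ for $n\geq d+1+2(k+4)^2$.
\end{enumerate}
\end{cor}

\begin{proof}
Part~(1) follows by inducing representations and using Shapiro's lemma. In~(2) the group equals $\EL_n(R)$ for $R=\F_q[t_1,\ldots,t_d]$ by~\cite{Suslin}, so only trivial coefficients remain to be treated. By Proposition~\ref{PropInj} its real homology in degrees at most $k$ is that of $\EL_\infty(R)$. This vanishes in positive degrees, because the groups $K_j(R)=K_j(\F_q)$ are finite for $j>0$~\cite{Q1,Q2}.
\end{proof}

\section{Higher Property (T) for Unitary Groups}

In this chapter we adapt the argument to quadratic modules. We first prove the algebraic statements on which Chapter~\ref{ChGL} relies. The one new difficulty is that the groups $N^\pm$ are no longer abelian, and we deal with it in Proposition~\ref{PropZeroU}.

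\subsection{The Complex and its Stabilisers}\label{SecCpxU}

Let $a\mapsto\overline a$ be an anti-involution of $R$ and let $\eps$ be a central element with $\eps\overline\eps=1$. A \emph{form parameter} is an additive subgroup $\Lambda$ with
\[\Lambda_{\min}=\{a-\eps\overline a\mid a\in R\}\subseteq\Lambda\subseteq\{a\in R\mid a+\eps\overline a=0\}\]
and $\overline a\Lambda a\subseteq\Lambda$ for all $a$. The rule $x\cdot a=\overline axa$ makes $\Lambda/\Lambda_{\min}$ an $R$-module, which we assume to be finitely generated. This is trivially so for $\Lambda=\Lambda_{\min}$. It also holds in the symplectic case, where the module is $R/2R$ and is generated by the square-free monomials in generators of $R$.

A \emph{quadratic module} is a module $X$ with a form $\lambda$, antilinear in the first and linear in the second variable, and a map $\mu\colon X\to R/\Lambda$ such that
\begin{align*}
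\lambda(x,y)&=\eps\overline{\lambda(y,x)},&\mu(x+y)&=\mu(x)+\mu(y)+\lambda(x,y),\\
\mu(xa)&=\overline a\mu(x)a,&\lambda(x,x)&=\mu(x)+\eps\overline{\mu(x)}.
\end{align*}
Its automorphism group is $U(X)$. A \emph{hyperbolic pair} $(e,f)$ satisfies $\mu(e)=\mu(f)=0$ and $\lambda(e,f)=1$. It spans an orthogonal summand $H$, and $g(X)$ is the largest $g$ such that $H^g$ is an orthogonal summand of $X$. An element $x$ is \emph{$\lambda$-unimodular} if $\lambda(X,x)=R$. The $p$-simplices of $W(X)$ are now sequences of $p+1$ mutually orthogonal hyperbolic pairs, and $X_\sigma$ is the orthogonal complement of $\sigma$.

The unitary stable rank is the least $n$ such that $(\mathrm S_n)$ holds and the group generated by the elementary unitary matrices is transitive on the unimodular elements of $H^{n+1}$ with any given value of $\mu$~\cite[Def.~3.1]{F}. In this chapter $s=\usr(R)$ is finite. We only need the inequality $\sr(R)\leq s$ and the following theorem.

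\begin{thm}[{Friedrich~\cite[Thm.~3.4, Cor.~3.13]{F}}]\label{ThmConnU}
For a quadratic module $X$ the semisimplicial set $W(X)$ is $\lfloor\frac{g(X)-s-3}{2}\rfloor$-connected. If $g(X)\geq s+1$ then $U(X)$ is transitive on the $\lambda$-unimodular elements with any given value of $\mu$.
\end{thm}

For $\mu(e)=0$, $\lambda(e,u)=0$, and $c\in\mu(u)$ there is an automorphism
\[\tau(e,u,c)(x)=x+u\lambda(e,x)-e\overline\eps\lambda(u,x)-e\overline\eps c\lambda(e,x),\]
and $g\tau(e,u,c)g^{-1}=\tau(ge,gu,c)$ for $g\in U(X)$. For a vertex $v=(e,f)$ let $T^+(v)$ consist of the $\tau(e,u,c)$ with $u\in X_v$. This is the group of automorphisms which fix $e$ and induce the identity on $e^\perp/eR$. It acts simply transitively on the elements $f'$ for which $(e,f')$ is a hyperbolic pair, as these are exactly the $f+u-e\overline\eps c$. We put $T^-(v)=T^+(f,e\overline\eps)$ and let $\EU(X)$ be the group generated by all $T^\pm(v)$.

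We fix a finitely generated quadratic module $M_0$ and put $X_m=M_0\oplus H^m$, $G_m=U(X_m)$, and $\Gamma_m=\EU(X_m)$. The standard vertices are the pairs $v_i=(e_i,f_i)$, and the rest of the notation is as in Section~\ref{SecCpx}. For $i\neq j$ the element $\tau(e_i,f_ja,0)$ maps $f_i$ to $f_i+f_ja$ and $e_j$ to $e_j-e_i\overline a$. These elements generate a copy of $\EL_m(R)$ in $\Gamma_m$, which contains the signed permutations of determinant one of the summands $H$.

\begin{lem}\label{LemTransU}
Lemmas~\ref{LemTrans} and~\ref{LemSub} hold for quadratic modules.
\end{lem}

\begin{proof}
Let $v_m=(e,f)$ and let $(x,y)$ be a hyperbolic pair. Write
\[x=x_0+\sum_{i<m}(e_ia_i+f_ib_i)+ea+fb,\qquad J=\lambda(M_0,x_0)+\sum Rb_i,\]
with $x_0\in M_0$. Then $\sum Ra_i+Ra+Rb+J=R$. The map $\tau(f,\sum e_it_i\overline\eps,0)$ replaces $a_i$ by $a_i+t_ia$ and changes $b$ by an element of $J$. By Lemma~\ref{LemFold} we can use it to achieve $\sum Ra_i+Rb+J=R$. In the same way, a map $\tau(e,\sum e_it_i,0)$ achieves $\sum Ra_i+J=R$.

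The component $x'$ of $x$ in $X_{m-1}$ is now $\lambda$-unimodular. By Theorem~\ref{ThmConnU} it lies in the $G_{m-1}$-orbit of some $e_1+f_1c$. So there is $u\in X_{m-1}$ with $\mu(u)=0$ and $\lambda(u,x')=\eps$, and applying $\tau(e,u(\overline a-1),0)$ makes $a=1$. Now $(f,x\overline\eps)$ is a hyperbolic pair, so an element of $T^-(v_m)$ makes $x=e$. An element of $T^+(v_m)$ then makes $y=f$. The second and third of these five maps both lie in $T^+(v_m)$, and Lemma~\ref{LemTrans} follows.

The parameter $u$ defines a surjective homomorphism $T^\pm(v)\to X_v$, under which $T^\pm(v;\sigma)$ is the preimage of $X_{(v,\sigma)}$. This gives Lemma~\ref{LemSub}~(1). An integral vector $\beta$ and covector $\alpha$ with $\alpha(\beta)=1$ define the hyperbolic pair $(\sum e_i\beta_i,\sum f_i\alpha_i)$. Its complement in $X_v$ is the sum of $M_0$, the kernel of $\alpha$ in the span of the $e_i$, and the annihilator of $\beta$ in the span of the $f_i$. The pairs used before therefore give Lemma~\ref{LemSub}~(2).
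\end{proof}

\subsection{The Groups $A^\pm$}

Let $r\geq3$ and write $X_{m+r}=X_m\oplus H^r$. From now on $e_i$ and $f_i$ denote the basis of the summand $H^r$, and $F=\EL_r(R)$ acts on it as above. Let $L$ be the span of $e_1,\ldots,e_r$. We define $N^+$ to be the group of automorphisms which fix $L$ pointwise and induce the identity on $L^\perp/L=X_m$. Recording the components in $X_m$ of the images of the $f_i$ gives an extension
\[1\longrightarrow Z\longrightarrow N^+\longrightarrow X_m^r\longrightarrow1,\]
where surjectivity follows by considering the $\tau(e_i,u,c)$ with $u\in X_m$.

The elements of $Z$ fix $X_m$ and $L$ pointwise and map $f_j$ to $f_j+\sum_ie_ic_{ij}$, where $\eps c_{ij}+\overline{c_{ji}}=0$ and $\eps c_{ii}\in\Lambda$. Thus, $Z$ is an additive group of matrices, and it is centralised by $N^+$ and $G_m$. It is the direct sum of the subgroups formed by the elements
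\[z_{ij}(a)=\tau(e_i,e_ja,0)\quad(i<j,\ a\in R)\qquad\text{and}\qquad z_i(c)=\tau(e_i,0,c)\quad(c\in\Lambda).\]
We use the notation $z_{ij}(a)$ for $i>j$ as well. In particular, $A^+=F\ltimes N^+$ lies in $\Gamma_{m+r}$. It contains $T^+(v_{m+r})$, which is generated by elements $\tau(e_r,u,c)\in N^+$ with $u\in X_m\oplus L$ and elements $\tau(e_r,f_ja,0)\in F$.

We define $N^-$ and $A^-$ by replacing each $(e_i,f_i)$ by $(f_i,e_i\overline\eps)$, which does not change $F$. As before, $G_m$ centralises $F$ and normalises $N^\pm$.

\begin{lem}\label{LemAffineU}
Lemma~\ref{LemAffine} holds for quadratic modules. Moreover, $F\ltimes Z$ has a gap on each of its representations.
\end{lem}

\begin{proof}
For $i\neq l$ let $g_{il}(a)\in F$ map $e_l$ to $e_l+e_ia$ and fix the other $e_j$. For distinct $i$, $j$, $l$ the formula for $\tau$ gives
\begin{align*}
g_{jl}(a)\,z_{il}(1)\,g_{jl}(a)^{-1}&=z_{il}(1)\,z_{ij}(a),\\
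g_{il}(a)\,z_{il}(1)\,g_{il}(a)^{-1}&=z_{il}(1)\,z_i(\overline a-\eps a),\\
g_{il}(a)\,z_l(c)\,g_{il}(a)^{-1}&\in z_l(c)\,z_i(ac\overline a)\,z_{il}(R).
\end{align*}
Hence, $Z=[F,Z]$. Moreover, each element of $Z$ is a product of boundedly many $F$-conjugates of the $z_{il}(\pm1)$ and the $z_l(\pm c)$, where $c$ runs through lifts of a finite generating set of $\Lambda/\Lambda_{\min}$. The proof of Lemma~\ref{LemAffineGap} now gives the gap. The proof of Lemma~\ref{LemAffine} applies to the quotient $N^+/Z=X_m^r$, and combining the statements for $Z$ and $N^+/Z$ proves that lemma for $N^+$. The case of $N^-$ is symmetric.
\end{proof}

The proofs of Lemmas~\ref{LemStab}, \ref{LemAffineGap}, \ref{LemGap}, \ref{LemAngle}, and~\ref{LemGarland} and of Proposition~\ref{PropInj} use the module structure only through facts which we have now established: the connectivity of $W_m$, Lemmas~\ref{LemTrans}, \ref{LemSub}, and~\ref{LemAffine}, the signed permutations, and the inclusions $T^\pm\leq A^\pm$. So these statements hold for quadratic modules with the same proofs. It remains to replace Proposition~\ref{PropZero}.

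\begin{prop}\label{PropZeroU}
Let $m\geq s+5$ and $r=3(2k+1)$. For a representation $V$ of $\Gamma_{m+r}$ without non-zero invariant vectors, the restriction $H^k(\Gamma_{m+r};V)\to H^k(\Gamma_m;V)$ is zero.
\end{prop}

\begin{proof}
Let $y$ be in the image. The group $F\ltimes Z$ centralises $\Gamma_m$, so $P_Fy=P_Zy=y$ by~\eqref{EqCentral}. Thus, $y$ lies in the summand $H^k(\Gamma_m;V^Z)$.

Divide the $r$ coordinates into $l=2k+1$ blocks of size three, and let $F_i\cong\EL_3(R)$ be the subgroup of $F$ belonging to the $i$-th block. The group $K=(\Gamma_m\times F_1\times\cdots\times F_l)\ltimes N^+$ acts on $V^Z$ through
\[K/Z=\Gamma_m\ltimes(A_1\times\cdots\times A_l),\qquad A_i=F_i\ltimes X_m^3.\]
Each $A_i$ is a quotient of the group $A^+$ for $r=3$ and so has a gap on $V^Z$. Put $\Pi=\prod_i(1-P_{A_i})$, acting on $V^Z$. We claim that $H^k(K;\Pi V^Z)=0$.

As $Z$ is abelian and acts trivially on $\Pi V^Z$, its Hochschild--Serre spectral sequence has
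\[E_2^{p,q}=H^p\bigl(K/Z;\Hom_\Q({\textstyle\bigwedge^q}(Z\otimes\Q),\Pi V^Z)\bigr).\]
Decomposing the matrices $(c_{ij})$ into blocks gives a $K$-invariant decomposition $Z=\bigoplus_{a\leq b}Z_{ab}$, and $A_i$ acts trivially on $Z_{ab}$ unless $i\in\{a,b\}$. So $\bigwedge^q(Z\otimes\Q)$ is a finite direct sum of $K$-modules $Y$, on each of which at least $l-2q$ of the $A_i$ act trivially. For each such $A_i$ the element $1-\nu$ given by its gap acts bijectively on $\Hom_\Q(Y,\Pi V^Z)$. Lemma~\ref{LemProduct} yields $E_2^{p,q}=0$ for $p<l-2q$. This includes all terms with $p+q=k$ and proves the claim.

We conclude that $\Pi y=0$, which is~\eqref{EqPi}. The argument following that equation applies to the action of the abelian group $N^+/Z$ on $V^Z$ and gives $P_{N^+}y=y$. By symmetry $P_{N^-}y=y$. So $y$ is fixed by $\frac12(P_{A^+}+P_{A^-})$, which has norm less than $1$ by Lemma~\ref{LemGap}, and hence $y=0$.
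\end{proof}

\subsection{Higher Property (T)}

The following theorem contains Theorem~B.

\begin{thm}\label{ThmMainU}
Let $R$, $\Lambda$, and $M$ be as in Theorem~B and let $\EU(M)\leq\Gamma\leq U(M)$. Let $\Gamma$ act by linear isometries on a Banach space $V$ with $V^{\EU(M)}=0$. Then $H^j(\Gamma;V)=0$ for all $j\leq k$ if
\begin{enumerate}
\item $V$ is a Hilbert space and $g(M)\geq\usr(R)+3(k+4)^2$, or
\item $R$ is commutative, $V$ is super-reflexive, and $g(M)\geq\usr(R)+3(k+4)^2+c$, where $c$ depends only on $k$ and the Banach space $V$.
\end{enumerate}
\end{thm}

\begin{proof}
We repeat the proof of Theorem~\ref{ThmMainGL} with $n_j=s+c+3(j+4)^2$ and $m=n-3(2j+1)$. Since $n_j-n_{j-1}=6j+21$, we still have $m\geq n_{j-1}+4$, and all other inequalities remain valid. In the last step we use Proposition~\ref{PropZeroU}.
\end{proof}

\section{Higher Property (T) and Finiteness Properties}

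In this chapter we prove Theorem~C. The construction is an analogue for rings of Abels' group~\cite{Abels}.

Let $\tilde R$ be the ring of upper triangular $3\times3$-matrices over $\Z[t]$ whose entries in positions $(1,1)$ and $(3,3)$ are integers. It is generated by the matrix units $e_{11}$, $e_{22}$, $e_{33}$, $e_{12}$, $e_{23}$ together with $te_{22}$. The subgroup $J=\Z[t]e_{13}$ is an ideal of square zero, and we put $R=\tilde R/J$.

The ring $R$ has a nilpotent ideal with quotient $\Z\times\Z[t]\times\Z$. Dividing by a nilpotent ideal does not affect the conditions $(\mathrm S_n)$, so $\sr(R)\leq3$. The upper left and lower right $2\times2$-blocks embed $R$ into a product of two matrix rings over $\Z[t]$. Hence, $\EL_n(R)$ is a linear group.

\begin{lem}\label{LemNotFP}
For $n\geq3$ the group $\EL_n(R)$ is finitely generated but not of type $\FP_2(\Q)$.
\end{lem}

\begin{proof}
The commutator relations between elementary matrices show that $\tilde\Gamma=\EL_n(\tilde R)$ is finitely generated, and hence so is its quotient $\Gamma=\EL_n(R)$. The kernel $K$ of $\tilde\Gamma\to\Gamma$ is a subgroup of the abelian group
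\[1+M_n(J)\cong\bigoplus_{i\geq0}M_n(\Z)\,t^i.\]
Conjugation by $\tilde\Gamma$ preserves each summand, because $\tilde R$ acts on $J$ through its two integer entries. So every finitely generated $\Q[\Gamma]$-submodule of $K\otimes\Q$ is finite-dimensional. On the other hand, $K$ contains all elementary matrices with off-diagonal entry in $J$, so $K\otimes\Q$ is infinite-dimensional.

Now choose a free group of finite rank $d$ mapping onto $\tilde\Gamma$, and let $K'$ be the kernel of its map to $\Gamma$. There is an exact sequence
\[0\longrightarrow H_1(K';\Q)\longrightarrow\Q[\Gamma]^d\longrightarrow\Q[\Gamma]\longrightarrow\Q\longrightarrow0.\]
If $\Gamma$ were of type $\FP_2(\Q)$ then $H_1(K';\Q)$ would be a finitely generated $\Q[\Gamma]$-module by Schanuel's lemma. This is impossible, since it surjects onto $K\otimes\Q$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Let $n=3+2(k+4)^2$ and $\Gamma=\EL_n(R)$. This group has $(T_k)$ by Theorem~A, and it is not of type $\FP_2(\Q)$ by Lemma~\ref{LemNotFP}. It is perfect, so for $[T_2]$ it remains to show that $H_2(\Gamma;\R)=0$. By Proposition~\ref{PropInj} we have
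\[H_2(\Gamma;\R)=H_2(\EL_\infty(R);\R)=K_2(R)\otimes\R.\]
Dennis--Geller~\cite{DG} have shown that $K_2$ of a triangular matrix ring, formed from two rings and a bimodule, is the sum of the $K_2$-groups of the two rings. Applying this twice, and using $K_2(\Z[t])=K_2(\Z)$~\cite{Q2}, we get $K_2(R)\cong K_2(\Z)^3\cong(\Z/2)^3$. Hence, $H_2(\Gamma;\R)=0$.
\end{proof}

\end{document}
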